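\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bm}{\mathbf m}
\newcommand{\bn}{\mathbf n}
\newcommand{\hY}{\widehat Y}
\newcommand{\hI}{\widehat I}
\newcommand{\tK}{\widetilde K}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\PL}{PL}
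\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Cut}{Cut}
\DeclareMathOperator{\Jn}{Join}

\title{A quantum McKay correspondence for Hilbert schemes of points on $\C^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We relate quasimap counts to the critical locus $\Hilb^n(\C^3)$ to the Gromov-Witten theory of symmetric products of $\C^3$. The vertex functions with critical descendents generate a $D$-module whose rank is the number of plane partitions of $n$. We prove that, at its irregular singular point, this module is a direct sum of pullbacks of the orbifold quantum connections of products $\prod_\zeta\Sym^{m_\zeta}(\C^3)$, where $\zeta$ runs over roots of unity and $\sum_\zeta\mathrm{ord}(\zeta)\,m_\zeta=n$. In particular, the quantum connection of $\Sym^n(\C^3)$ is a direct summand. This is a three-dimensional counterpart of the genus zero crepant resolution theorem for $\Hilb^n(\C^2)$. The summands have the same labels as the semiorthogonal decomposition of P\u adurariu and Toda.

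The proof constructs all formal solutions at infinity from twisted traces on a shuffle algebra, and identifies them by a rigidity theorem for shift operators.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
The quantum cohomology of $\Hilb^n(\C^2)$ agrees, after analytic continuation, with that of the orbifold $\Sym^n(\C^2)$ \cite{OP,BP,BG,PTs}. This is the geometric core of the Gromov-Witten/Donaldson-Thomas correspondence for local curves in 3-folds.

Cao and Zhao \cite{CZ} developed quasimap theory for critical loci, with $\Hilb^n(\C^3)$ as the main example. Its quasimaps are stable pairs on local curves in Calabi-Yau 4-folds, and they computed its vertex function and Bethe equations. It is natural to ask which Gromov-Witten theory these counts describe. The answer cannot be just $\Sym^n(\C^3)$: the orbifold has one state for each partition of $n$, while the Hilbert scheme has one for each plane partition. We answer the question for the quantum connection. One needs a symmetric product for every root of unity, in accordance with the identity
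\begin{equation}\label{macmahon}
\sum_n\PL(n)q^n=\prod_{k\geqslant1}(1-q^k)^{-k}=\prod_{\zeta}\prod_{m\geqslant1}(1-q^{o_\zeta m})^{-1}.
\end{equation}
Here $\PL(n)$ counts plane partitions, and $o_\zeta$ is the order of the root of unity $\zeta$.

\subsection{Vertex functions}
\begin{setting}\label{setting}
The Calabi-Yau torus $\mathsf T$ acts on $\C^3$ with weights $t_1+t_2+t_3=0$. Put
$$K=\C(t_1,t_2),\qquad \kappa=t_1t_2t_3,\qquad \omega(x)=\frac{(x+t_1)(x+t_2)(x+t_3)}{x}.$$
Let $X_n$ be the quotient by $\mathrm{GL}_n$ of the cyclic locus in $\C^n\oplus\End(\C^n)^{\oplus3}$. Then $\Hilb^n(\C^3)$ is the critical locus of $\mathrm{tr}\,B_1[B_2,B_3]$ on $X_n$. Let $x_1,\dots,x_n$ be the Chern roots of the tautological bundle.

Let $\Lambda_n=K[s_1,\dots,s_n]^{S_n}$, with the shuffle product
$$(G*F)(s)=\sum_{I\sqcup I'}G(s_I)F(s_{I'})\prod_{i\in I,\,j\in I'}\omega(s_i-s_j).$$
Let $Y_n\subseteq\Lambda_n$ be the ideal of polynomials which vanish when $\{s_1-s_2,s_2-s_3,s_3-s_1\}=\{t_1,t_2,t_3\}$ (the \emph{wheel condition}). Then $Y=\bigoplus_nY_n$ is a subalgebra.
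\end{setting}

The algebra $Y$ is the shuffle realization of the localized critical cohomological Hall algebra of $\C^3$ \cite{SV,RSYZ,Dav}. So $Y_n$ is the space of critical descendents, viewed as ordinary classes on the ambient stack. For $F\in\Lambda_n$, the \emph{vertex function} with descendent $F$ is the quasimap $I$-function (see \cite{W})
\begin{equation}\label{vertex}
V(F)=\sum_{d\in\mathbb N^n}\frac{z^{\sum_is_i/\hbar}\,F(s)}{\prod_i(x_i)_{d_i}}\prod_{i\neq j}\frac{(x_i-x_j)_{d_i-d_j}}{\prod_{a=1}^3(x_i-x_j+t_a)_{d_i-d_j}},\qquad s=x+d\hbar,
\end{equation}
where $(y)_d=\prod_{k\leqslant d}(y+k\hbar)/\prod_{k\leqslant0}(y+k\hbar)$. We expand its coefficients in $\hbar^{-1}$ and regard them as elements of $H_{\mathsf T}(X_n)\otimes K(\!(\hbar^{-1})\!)$.

\begin{definition}
The \emph{quantum $D$-module} $\mathcal M_n$ of $\Hilb^n(\C^3)$ is the $K[\hbar,z]$-span of the series $V(F)$ with $F\in Y_n$. It carries the connection $\nabla=\hbar z\partial_z$, and $\nabla V(F)=V\big((\sum_is_i)F\big)$.
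\end{definition}

Up to the reflection formula and a change of variables, the summand of \eqref{vertex} is the contour integrand of \cite[\S7]{CZ}. An $R$-twist of the $a$-th loop by $\mathcal O(-1)$ multiplies it by $\pm D_a$, where
\begin{equation}\label{Da}
D_a=D_{a,n}:=t_a^n\prod_{i<j}\big((s_i-s_j)^2-t_a^2\big)\in Y_n.
\end{equation}
Thus $\mathcal M_n$ contains the ambient form $V(D_af)$ of the $R$-twisted vertex functions with tautological descendents $f\in\Lambda_n$. We take the series \eqref{vertex} as the definition, so no statement about virtual classes or orientations enters the proofs.

For $G\in\Lambda_k$ and $c\in\C$, write $G^+=s_1\cdots s_k\,G$ and $T^cG=G(s_1+c\hbar,\dots,s_k+c\hbar)$.

\begin{theorem}\label{thm:cocenter}
The module $\mathcal M_n$ is free of rank $\PL(n)$. The map $V$ identifies it with
$$\mathcal C_n:=Y_n[\hbar,z]\big/\big\langle G^+*F-z^kF*TG\ \big|\ G\in Y_k,\ F\in Y_{n-k},\ k\geqslant1\big\rangle.$$
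\end{theorem}

\subsection{Decomposition at infinity}
Let $\bm=(m_\zeta)$ be a family of non-negative integers indexed by roots of unity, with $\sum_\zeta o_\zeta m_\zeta=n$. Put
$$\Sym^\bm(\C^3)=\prod_\zeta\big[(\C^3)^{m_\zeta}/S_{m_\zeta}\big],\qquad \theta_\bm=\sum_\zeta o_\zeta m_\zeta\,\zeta.$$
Let $H_\bm$ be the localized $\mathsf T$-equivariant orbifold cohomology of $\Sym^\bm(\C^3)$, with big quantum product $\star_\tau$. Let $L(\tau)=1+O(\hbar^{-1})$ be its fundamental solution, normalized by $L(0)=1$ and $\hbar\partial_\phi L=L\circ(\phi\,\star_\tau)$. Write $\mathbf 1^\zeta_{(2)}$ for the transposition class of the factor $\zeta$, and fix numbers $\gamma_\zeta$ with $\gamma_\zeta^2=-o_\zeta^3/\zeta$.

\begin{theorem}\label{thm:main}
There are mirror maps
$$\tau_\bm=\theta_\bm z\cdot\mathbf1+z^{-1/2}\sum_\zeta\gamma_\zeta\mathbf 1^\zeta_{(2)}+O(z^{-1})\ \in\ H_\bm(\!(z^{-1/2})\!)$$
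and an isomorphism of $K[\hbar](\!(z^{-1/2})\!)$-modules
$$\Psi=(\Psi_\bm):\ \mathcal M_n\otimes_{K[\hbar,z]}K[\hbar](\!(z^{-1/2})\!)\xrightarrow{\ \cong\ }\bigoplus_\bm H_\bm[\hbar](\!(z^{-1/2})\!)$$
with the following properties.
\begin{enumerate}
\item $\Psi_\bm\circ\nabla=\big(\hbar z\partial_z+(z\partial_z\tau_\bm)\star_{\tau_\bm}\big)\circ\Psi_\bm$.
\item The components of $L(\tau_\bm)\Psi_\bm$ are the explicit formal Gaussian integrals \eqref{Inu}, assembled as in \eqref{Ihat}. In particular these integrals span a family of tangent spaces to the Givental cone of $\Sym^\bm(\C^3)$.
\end{enumerate}
\end{theorem}

The summand with $m_1=n$ is the quantum connection of $\Sym^n(\C^3)$. The essential point is that $\Psi$ and $\Psi^{-1}$ are \emph{polynomial} in $\hbar$ at each order in $z^{-1/2}$. Setting $\hbar=0$ gives the spectrum of quantum multiplication. Let $c(\lambda)$ be the sum of the contents of a partition $\lambda$.

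\begin{corollary}\label{cor}
The operator induced by $\nabla$ on $\mathcal M_n/\hbar\mathcal M_n$ is diagonalizable over $K(\sqrt\kappa)(\!(z^{-1/2})\!)$. Its eigenvalues are indexed by families of partitions $(\lambda^\zeta)$ with $\sum_\zeta o_\zeta|\lambda^\zeta|=n$, and have the form
$$z\sum_\zeta o_\zeta|\lambda^\zeta|\,\zeta-\frac12\sqrt{\frac\kappa z}\,\sum_\zeta\gamma_\zeta\,c(\lambda^\zeta)+O(z^{-1}).$$
\end{corollary}

Our results are in genus zero and formal in $z^{-1/2}$. We do not compare pairings or higher genus invariants.

\subsection{Method}
For large $z$, the variables $s_i$ gather in clusters near the points $\zeta z$, and a cluster of size $k$ contributes only if $\zeta^k=1$. In \S\ref{sec:traces} we attach to such a cluster a twisted trace on $Y_k$. In \S\ref{sec:formal} we assemble these traces into a basis of formal solutions. A shift of the equivariant parameters acts diagonally on this basis, and the eigenvalues are the same ratios of $\Gamma$-functions as in the quantum Riemann-Roch theorem for $\Sym^\bm(\C^3)$. In \S\ref{sec:rigid} we show that this fact, together with one Taylor coefficient of the connection, determines the Givental cone.

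\subsection{Connections to other works}
Cao, Okounkov, Zhou and Zhou express quantum multiplication by divisors on critical cohomology, including that of $\Hilb^n(\C^3)$, in terms of shifted Yangians \cite{COZZ1,COZZ2}. They also prove that in this example critical cohomology injects into ambient cohomology after localization. Theorem \ref{thm:main} concerns the opposite end $z=\infty$ and the comparison with Gromov-Witten theory. Karpov and Thimm \cite{KT} prove the correspondence between Gromov-Witten and stable pair invariants of Calabi-Yau 4-folds with primary insertions, in the form proposed by Cao, Maulik and Toda. That statement is non-equivariant and involves curves of genus zero and one. To our knowledge, no comparison between the quantum connections of $\Hilb^n(\C^3)$ and $\Sym^n(\C^3)$ was known for general $n$.

P\u adurariu and Toda \cite{PT} decompose the category of matrix factorizations on $X_n$ into products of quasi-BPS categories of slopes $b/a\in[0,1)$, and propose to compare these with symmetric products. Under $\zeta=e^{2\pi ib/a}$ their summands have the same labels as ours, as one expects from Iritani's theorem on blowups \cite{Ir1}. In physics, symmetric products are predicted to describe the vacua of two-dimensional maximally supersymmetric Yang-Mills theory \cite{DVV,Ko}.

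Several ideas in the proof come from elsewhere. Quotients of shuffle algebras by twisted commutators were used for the Bethe ansatz by Feigin, Jimbo, Miwa and Mukhin \cite{FJMM}. Specialization to strings is from \cite{FHHSY,N}, and the PBW theorem for $Y$ is in \cite{SV}. We reprove the latter with the estimates that we need. Cluster expansions of such integrals appear in \cite{NS}, and the use of shift operators follows \cite{OP,Ir2}.

\section{The shuffle algebra}\label{sec:shuffle}
In this section we construct generators of $Y$ and estimate their growth when groups of variables move apart.

\subsection{Growth along clusters}
Let $\nu=(\nu_1,\dots,\nu_r)$ be a composition of $n$, and divide the variables into blocks $B_1,\dots,B_r$ of these sizes. For $F\in\Lambda_n$, let $F_\nu$ be obtained from
$$F(s)\Big/\prod_{b<c}\ \prod_{i\in B_b,\,j\in B_c}\omega(s_i-s_j)$$
by adding $X_b$ to each variable of $B_b$. Let $d_\nu(F)$ be the degree of $F_\nu$ as a rational function of $X=(X_1,\dots,X_r)$, and put
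$$v(F)=\max_\nu\big(d_\nu(F)+r\big).$$
Multiplication by $f\in\Lambda_n$ raises $v$ by at most $\deg f$.

Since $\sum_at_a=0$, we have $\omega(y)/\omega(-y)=1+O(y^{-3})$. This gives the \emph{product rule}: $(G*F)_\nu$ is a sum over the ways of sharing each block between $G$ and $F$, and each term is
\begin{equation}\label{rule}
G_{\nu'}\,F_{\nu''}\cdot\big(1+O(X^{-3})\big)\cdot\prod\omega(s_i-s_j).
\end{equation}
The last product is over variables $s_i$ of $G$ and $s_j$ of $F$ in a common block. If $\nu',\nu''$ have $r',r''$ non-zero parts, then $r'+r''-r$ is the number of blocks which are actually split. Hence $v$ is an algebra filtration.

Let $\varphi_\nu(F)\in K[X]$ be the value of $F$ when each $B_b$ is specialized to the \emph{string} $X_b,X_b+t_1,\dots,X_b+(\nu_b-1)t_1$.

\begin{lemma}[\cite{FHHSY,N}]\label{strings}
Let $F\in Y_n$ be non-zero, and let $\nu$ be the lexicographically largest partition with $\varphi_\nu(F)\neq0$. Then the leading form of $\varphi_\nu(F)$ is $\prod_{b<c}(X_b-X_c)^{2\nu_b\nu_c}$ times an $\Aut(\nu)$-symmetric polynomial of degree at most $d_\nu(F)$. In particular $d_\nu(F)\geqslant0$.
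\end{lemma}
\begin{proof}
Fix $b<c$ and specialize $B_b$ first. The wheel condition gives $2(\nu_b-1)$ linear factors for each variable of $B_c$. In addition, $\varphi_\nu(F)$ vanishes when an entry of the string $B_c$ equals $X_b-t_1$ or $X_b+\nu_bt_1$, because the two strings then rearrange into strings for a larger partition. These $2\nu_c$ factors are distinct from each other and from the previous ones. Altogether we obtain $2\nu_b\nu_c$ linear factors with leading form $X_b-X_c$.
\end{proof}

For $F\in Y_k$, let $\varphi(F)(x)$ be the value of $F$ on the string with center $x$, divided by $\prod_{i>j}\omega((i-j)t_1)$. As $\omega(-t_1)=0$, only one term of a shuffle product survives on a string. So for $G\in Y_k$ and $F\in Y_l$,
\begin{equation}\label{phi}
\varphi(G*F)(x)=\varphi(G)(x+lt_1/2)\,\varphi(F)(x-kt_1/2).
\end{equation}

\subsection{Generators}
Write $\bar s$ for the mean of the variables. Call $F\in Y_k$ \emph{primitive} if $d_\nu(F)\leqslant2-2r$ for all $\nu$. A primitive element is translation invariant, and by Lemma \ref{strings} it is determined by the constant $\varphi(F)$.

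\begin{prop}\label{ek}
For each $k\geqslant 1$ there is a primitive $e_k\in Y_k$ with $\varphi(e_k)=t_1^{k-1}$. One has
\begin{equation}\label{comm}
[e_k,e_l]=0,\qquad[\bar se_k,e_l]=l\,e_{k+l}.
\end{equation}
The part of degree $2-2r$ of $(e_k)_\nu$ is a function of $X$ times $e_{\nu_1}\otimes\cdots\otimes e_{\nu_r}$.
\end{prop}
\begin{proof}
Let $F$ be primitive, and consider the coefficients of the part of $F(s+X)$ of the largest allowed degree in $X$. Apply primitivity to the refinements of $\nu$ which subdivide one block. This shows that the coefficients are primitive in each block, which gives the last claim once the $e_{\nu_b}$ exist.

Put $e_1=1$ and induct on $n=k+l$. Consider $[\bar s^ie_k,e_l]_\nu$ for $i\in\{0,1\}$ and $r\geqslant2$, using \eqref{rule}.
\begin{itemize}
\item Terms with no split block cancel up to $O(X^{-3})$, so they have degree at most $i+1-2r$.
\item Terms with one split block have degree at most $i+2-2r$. Their part of this degree contains a commutator $[e_{k'},e_{l'}]$ with $k'+l'<n$, and so it vanishes.
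\item All other terms have degree at most $i-2r$.
\end{itemize}
Thus $[e_k,e_l]$ is primitive, and it vanishes by \eqref{phi}. Then $[\bar se_k,e_l]$ is translation invariant, hence also primitive, and \eqref{phi} gives it the value $lt_1^{n-1}$.
\end{proof}

By \eqref{comm}, $e_k$ is symmetric in $t_1,t_2,t_3$, and homogeneous of degree $k^2-1$ in $(s,t)$. Put $e_{k,j}=\bar s^je_k$, and $e_\mu=e_{\mu_1}*e_{\mu_2}*\cdots$ for a partition $\mu$.

\begin{prop}\label{pbw}
The algebra $\gr_vY$ is the polynomial algebra on the $e_{k,j}$, and $v(e_{k,j})=j+1$. Moreover
$$v([G,F])\leqslant v(G)+v(F)-2.$$
The $e_\mu$ span the space of $F\in Y$ with $d_\nu(F)\leqslant0$ for all $\nu$.
\end{prop}
\begin{proof}
Take a product of $\ell$ elements $e_{k_b,j_b}$, and put $N=\sum(j_b+1)$. In its expansion along $\nu$, a term in which the $b$-th factor meets $r_b$ blocks has degree at most
\begin{equation}\label{estimate}
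\sum_b(j_b+2-2r_b),\qquad\text{where }\sum_br_b\geqslant\max(\ell,r).
\end{equation}
So $v\leqslant N$, and the part of degree $N-r$ vanishes unless $\nu$ is a rearrangement of $(k_b)$. In that case it is the symmetrization of $\prod X_b^{j_b}$ times $\bigotimes e_{k_b}$. Hence the $e_{k,j}$ commute in $\gr_vY$, and their monomials are linearly independent there.

By Lemma \ref{strings}, the dimension of $\{v\leqslant N\}\subseteq Y_n$ is at most the sum, over partitions $\nu$ of $n$, of the dimension of the space of $\Aut(\nu)$-symmetric polynomials of degree at most $N-r$. This is the number of monomials with $v\leqslant N$. The same count proves the last claim.

It remains to bound $[e_{k,i},e_{l,j}]$. For $r=1$, the coefficient of $X^{i+j}$ is $[e_k,e_l]=0$. For $r\geqslant2$, the product rule gives $d_\nu\leqslant i+j+2-2r$. In both cases $d_\nu+r\leqslant i+j$.
\end{proof}

\begin{lemma}\label{Dlemma}
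We have
\begin{gather}
\sum_{n\geqslant 0}D_{a,n}q^n=\exp\Big(t_a\sum_{k\geqslant1}\frac{(-1)^{k-1}}ke_kq^k\Big),\label{Dexp}\\
(e_{k+l})_{(k,l)}=\frac{\kappa\,(k+l)}{(X_1-X_2)^2}\,e_k\otimes e_l+O(X^{-3}).\label{cut}
\end{gather}
\end{lemma}
\begin{proof}
By symmetry take $a=1$, and let $D$ be the left side of \eqref{Dexp}. By Proposition \ref{pbw}, its coefficients lie in $K[e_1,e_2,\dots]$. On this ring, $\delta F=\sum_{k,l\geqslant0}F_{(k,l)}$ is multiplicative modulo $X^{-3}$, where $X=X_1-X_2$. We have
$$\delta e_n=e_n\otimes1+1\otimes e_n+X^{-2}\sum_{k+l=n}c_{kl}\,e_k\otimes e_l$$
for some constants $c_{kl}$. Since $(y^2-t_1^2)/\omega(y)=1-t_2t_3y^{-2}+O(y^{-3})$,
$$\delta\log D=\log D\otimes1+1\otimes\log D-t_2t_3X^{-2}\,(q\partial_q\log D)\otimes(q\partial_q\log D).$$
The constant term in $X$ shows that $\log D$ is linear in the $e_k$. Its coefficients are found from $\varphi(D)=1+t_1q$. The term in $X^{-2}$ then gives $c_{kl}=\kappa(k+l)$.
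\end{proof}

\section{Twisted traces}\label{sec:traces}
In this section we show that $V$ factors through $\mathcal C_n$, and we construct the functional attached to one cluster.

\subsection{Relations among vertex functions}
\begin{lemma}\label{relations}
\begin{enumerate}
\item $\mathcal C_n$ is generated by $\PL(n)$ elements, and $\nabla=\hbar z\partial_z+\sum_is_i$ acts on it.
\item $V(G^+*F)=z^kV(F*TG)$ for all $G\in\Lambda_k$ and $F\in\Lambda_{n-k}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The element $e_{k,j}^+$ has the same symbol as $e_{k,j+k}$. So the relations lower the filtration of any monomial containing some $e_{k,j}$ with $j\geqslant k$. The remaining monomials are counted by \eqref{macmahon}. The operator $\nabla$ sends the relation for $(G,F)$ to the sum of those for $((\sum s_i)G,F)$ and $(G,(\sum s_i)F)$.

(2) Let $c(d)$ be the summand of $V(1)$, and let $1_I$ be the indicator vector of a $k$-element subset $I$. Then
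$$c(d)\prod_{i\in I}s_i\prod_{i\in I,\,j\notin I}\omega(s_i-s_j)=z^kc(d-1_I)\prod_{i\in I,\,j\notin I}\omega(s_j-s_i+\hbar).$$
So the terms of $V(G^+*F)$ with $d_i>0$ for all $i\in I$ add up to $z^kV(F*TG)$. Group the other terms according to the set $I_0=\{i\in I\mid d_i=0\}\neq\emptyset$. Each contains the factor $\prod_{i\in I_0}x_i\prod_{i\in I_0,\,j\notin I_0}\omega(x_i-x_j)$. Their remaining poles along $x_i=x_j$ are simple and cancel by symmetry. So the coefficients of their sum are combinations of elements $G_1^+*F_1$. Such a class is pushed forward from the locus where the framing vector lies in a proper subrepresentation, and hence it vanishes on $X_n$.
\end{proof}

\subsection{The pair kernel}
There is a unique series $W(x)\in x^{-2}+x^{-3}K[\hbar^{\pm1}][\![x^{-1}]\!]$ with
$$W(x)\,\omega(x)=W(x-\hbar)\,\omega(\hbar-x).$$
It is found by solving recursively for $\log(x^2W)$, and by uniqueness it is even. So $R:=W\omega$ satisfies
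\begin{equation}\label{R}
R(x)=1+O(x^{-2}),\qquad R(x+\hbar)=R(-x).
\end{equation}
Throughout, we put $t'=(t_1-\hbar,\,t_2+\hbar,\,t_3)$, and a prime on $W$, $J$, $I$, $D_a$ or $\Phi$ means the substitution $t\mapsto t'$. Both sides of
\begin{equation}\label{Wshift}
(x^2-t_1^2)\,W(x)=(x^2-t_2'^2)\,W'(x)
\end{equation}
have leading term $1$ and satisfy the same first order difference equation, so \eqref{Wshift} holds. When $\hbar=-t_3/N$ for an integer $N\geqslant1$, one checks directly that
\begin{equation}\label{Wrat}
W(x)=\frac{x\prod_{|j|<N}(x+j\hbar)}{\prod_{j=0}^N\big(x^2-(t_1-j\hbar)^2\big)}.
\end{equation}

\subsection{The trace of a cluster}
Write $Y_k=Y_k^0[\bar s]$, where $Y_k^0$ consists of the translation invariant elements. A functional on $Y_k^0$ is extended to $Y_k$ linearly over $\bar s$.

\begin{prop}\label{J}
Let $k=o_\zeta m$. There is a unique $J=J_{k,\zeta}:Y_k^0\to K[\hbar^{\pm1}]$ with $J(e_k)=1$ and
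\begin{equation}\label{Jrel}
J(G*F)=\zeta^{-l}J\big(T^{-l/k}(F*TG)\big),\qquad G\in Y_l,\ F\in Y_{k-l}.
\end{equation}
It has the following properties.
\begin{enumerate}
\item $J(e_\mu)=(k/\hbar)^{\ell(\mu)-1}$ if $o_\zeta$ divides all parts of $\mu$, and $J(e_\mu)=0$ otherwise.
\item $J(D_a)=(-1)^{k+m}\frac\hbar k\binom{mt_a/\hbar}{m}$.
\item $J(D_1f)/J(D_1)=J'(D_2'f)/J'(D_2')$ for all $f\in\C[s]^{S_k}$.
\item At $\hbar=-t_3/N$, the functional $J$ extends to $\Lambda_k$, and \eqref{Jrel} holds for all $G\in\Lambda_l$, $F\in\Lambda_{k-l}$.
\end{enumerate}
\end{prop}
\begin{proof}
The relations \eqref{Jrel} span a submodule of $Y_k[\hbar^{\pm1}]$ which is stable under translation and under multiplication by $\bar s$. So the quotient has the form $Q[\bar s]$.

We claim that $e_k$ generates $Q$. Represent a combination of products $e_{k_1,j_1}*\cdots*e_{k_r,j_r}$, with the $k_b$ fixed and $r\geqslant2$, by a polynomial in $X_1,\dots,X_r$. Apply the relation with $G$ equal to the first factor. If $\zeta^{k_1}\neq1$, its symbol in $\gr_vY$ is multiplication by $1-\zeta^{-k_1}$. Otherwise, by Proposition \ref{pbw}, its symbol is given by the operator
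$$-\hbar\Big(\partial_{X_1}-\frac{k_1}k\sum_b\partial_{X_b}\Big).$$
Both operators are surjective on polynomials. The claim follows by induction on $v$, and it gives uniqueness.

For existence, it suffices to show that the cyclic $K[\hbar^{\pm1}]$-module $Q$ has a non-zero fiber at $\hbar=-t_3/N$ for every $N\geqslant1$. For $F\in\Lambda_k$, put
\begin{equation}\label{residue}
J_N(F)=\sum_{d\in\Z^k/\Z(1,\dots,1)}\zeta^{-\sum d_i}\,\Res_d\Big(F(s)\prod_{i<j}W(s_i-s_j)\Big).
\end{equation}
Here $\Res_d$ is the residue, with $\bar s$ fixed, along the $k-1$ hyperplanes $s_{i+1}-s_i=t_1+(d_{i+1}-d_i)\hbar$. By \eqref{Wrat}, the poles along these hyperplanes are at most simple, and no other polar hyperplane passes through their intersection. So $J_N$ is a finite combination, with non-zero coefficients, of evaluations at distinct configurations. One of them is the string, where $e_k\neq0$. Since $Y_k$ is an ideal, $J_N$ does not vanish on $Y_k$.

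By \eqref{R}, the substitution $s\mapsto s+\hbar1_I$ takes the $I$-th term of $(G*F)\prod W$ to the corresponding term of $(F*TG)\prod W$. It shifts $d$ by $1_I$ and $\bar s$ by $l\hbar/k$. Hence $J_N$ satisfies \eqref{Jrel}. This proves existence and (4), and shows that $J$ specializes to $J_N/J_N(e_k)$.

By \eqref{Wshift}, the integrands in \eqref{residue} for $D_1f$ at $t$ and for $D_2'f$ at $t'$ are proportional. The sets of hyperplanes also agree. So (3), with denominators cleared, holds on infinitely many planes $t_3=-N\hbar$. Both sides are rational in $(t,\hbar)$, so it holds identically.

For (1), take $F=e_\mu$. If $\zeta^l\neq1$, then $G=e_l$ gives $J(e_l*e_\mu)=0$. If $\zeta^l=1$, then $G=\bar se_l$ gives
$$\hbar\,(1-l/k)\,J(e_l*e_\mu)=J([\bar se_l,e_\mu]).$$
Now (1) follows from \eqref{comm} by induction on the number of parts. By (1) and \eqref{Dexp}, $J(D_a)$ is $\hbar/k$ times the coefficient of $q^k$ in $\big(1-(-q)^{o_\zeta}\big)^{mt_a/\hbar}$. This gives (2).
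\end{proof}

\section{Formal solutions at infinity}\label{sec:formal}
Put $u=z^{-1/2}$ and $\mathcal O=K[\hbar](\!(u)\!)$. We fix a finite, totally ordered set of roots of unity, called \emph{colors}. All degrees $n$ are treated at once. Statements about $\mathcal C_n$ assume that every root of order at most $n$ is a color.

\subsection{The colored shuffle algebra}
A \emph{content} $\bn=(n_\zeta)$ prescribes $n_\zeta$ variables of color $\zeta$, which we write as $s_i=\zeta z+y_i$. Let $\Omega_\bn=\prod\omega(s_i-s_j)$, taken over the pairs where the color of $i$ precedes that of $j$. Let $\hY_\bn$ be the space of series
$$F=\Omega_\bn\sum_ju^jF_j,\qquad F_j\in\Big(\bigotimes_\zeta Y_{n_\zeta}\Big)[\hbar]\ \text{ in the variables }y,$$
such that $F_j=0$ for $j\ll0$ and $j-v(F_j)\to\infty$. Put $\val F=\min_j(j-v(F_j))$.

The shuffle formula, with shuffles inside each color and with all factors $\omega(s_i-s_j)$ included, makes $\hY=\bigoplus\hY_\bn$ an algebra. Expansion at all colorings is a homomorphism $Y[\hbar,z]\to\hY$. After division by $\Omega_\bn$, the product differs from that of $\bigotimes_\zeta Y$ by ratios $\omega(s_i-s_j)/\omega(s_j-s_i)=1+O(u^6)$ between different colors. Proposition \ref{pbw} therefore gives the following facts.
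\begin{itemize}
\item $\gr_{\val}\hY$ is the polynomial algebra over $K[\hbar,u^{\pm1}]$ on the elements $(u\bar y)^j\eps_{k,\zeta}$ of valuation $0$, where $\eps_{k,\zeta}:=u\,e_k$ in color $\zeta$.
\item $\val[G,F]\geqslant\val G+\val F+2$.
\end{itemize}
The operator $\nabla=\hbar z\partial_z+\sum s_i$, with the derivative taken at fixed $s$, is a derivation of $\hY$.

Let $H=K[p_{k,\zeta}\mid\zeta^k=1]$, graded by content. For a monomial $p_\mu\in H$ with $\ell(\mu)$ factors, let $\eps_\mu$ be the corresponding product of the $\eps_{k,\zeta}$, with colors in increasing order. Define new variables by
\begin{equation}\label{P}
P_{m,\zeta}=\frac{m\gamma_\zeta}{o_\zeta}\,p_{o_\zeta m,\zeta}.
\end{equation}
We identify $H_\bm$ with the part of $H$ of content $(o_\zeta m_\zeta)$. The unit of the sector of cycle type $(\mu^\zeta)$ corresponds to $\prod_\zeta P_{\mu^\zeta,\zeta}/\mathfrak z_{\mu^\zeta}$, where $\mathfrak z_\mu$ is the order of the centralizer. Let $n$ and $\theta$ also denote the operators acting on $H_\bm$ by the scalars $n$ and $\theta_\bm$. In the variables of color $\zeta$, put
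$$\Jn_\zeta=\frac12\sum_{i,j}ijP_{i+j}\partial_{P_i}\partial_{P_j},\qquad\Cut_\zeta=\frac12\sum_{i,j}(i+j)P_iP_j\partial_{P_{i+j}}.$$

\subsection{Construction of solutions}
Let
$$\Gamma^*(y)=\exp\sum_{i\geqslant1}\frac{B_{2i}}{2i(2i-1)}\,y^{1-2i}$$
be Stirling's series, so that $\Gamma(1+y)\sim\sqrt{2\pi y}\,(y/e)^y\,\Gamma^*(y)$. Put
$$w_\zeta(s)=u\Big(\frac s{\zeta z}\Big)^{-1/2}\exp\Big(\frac s\hbar\Big(1-\log\frac s{\zeta z}\Big)\Big)\Big/\,\Gamma^*(s/\hbar).$$
Expanded at $s=\zeta z+\xi/u$, this is $u\,e^{\zeta z/\hbar}e^{-\xi^2/2\hbar\zeta}(1+O(u))$, with coefficients polynomial in $\xi$ and $\hbar^{\pm1}$. It satisfies
\begin{equation}\label{w}
s\,w_\zeta(s)=\zeta z\,w_\zeta(s-\hbar),\qquad\hbar z\partial_zw_\zeta=s\,w_\zeta.
\end{equation}

Fix a monomial $p_\nu=\prod_{b=1}^rp_{k_b,\zeta_b}$ of content $\bn$, with an order of its factors. Divide the variables into blocks $B_b$ of size $k_b$ and color $\zeta_b$, and substitute
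$$s_i=\zeta_bz+\xi_b/u+\eta_i,\qquad i\in B_b.$$
For $F\in\hY_\bn$ define
\begin{equation}\label{Inu}
I_\nu(F)=u^{-r}\int d\xi\ \Big(\bigotimes_bJ_{k_b,\zeta_b}\Big)\Big(F(s)\prod_iw_{\zeta(i)}(s_i)\prod_{b<c}\ \prod_{i\in B_b,\,j\in B_c}W(s_i-s_j)\Big),
\end{equation}
where $\zeta(i)$ is the color of $s_i$. We set $I_\nu=0$ on the other contents.

The formula is read as follows. Expand the integrand in $u$, apply $J_{k_b,\zeta_b}$ in the variables $\eta$ of the block $B_b$, and set their mean to zero. Each coefficient is then the Gaussian $\exp(-\sum_bk_b\xi_b^2/2\hbar\zeta_b)$ times a rational function, with poles only at $\xi_b=\xi_c$ for blocks of equal color. Integrate it over $\xi_b\in\sqrt{\hbar\zeta_b}\,(\mathbb R\pm b\sqrt{-1})$ for $\hbar>0$, with one sign for all $b$ and one square root for each color. Average over the two signs, and normalize so that the Gaussian has integral $1$. This integral kills total derivatives. It sends the Gaussian times a homogeneous function of degree $d$ to a multiple of $\hbar^{d/2}$, which is zero for odd $d$.

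We assemble these functionals into a map to $H$, and define $\hI$ and $\Phi$, by
\begin{equation}\label{Ihat}
I(F)=\sum_\nu\frac{I_\nu(F)}{|\Aut\nu|}\,p_\nu=u^ne^{\theta z/\hbar}\,\hI(F),\qquad\Phi(p_\mu)=\hI(\eps_\mu).
\end{equation}

\begin{prop}\label{solutions}
\begin{enumerate}
\item $\hI(F)\in u^{\val F}H[\hbar^{\pm1}][\![u]\!]$.
\item $I(\nabla F)=\hbar z\partial_zI(F)$, and $I(G^+*F)=z^kI(F*TG)$ for $G\in\hY$ in $k$ variables.
\item $\Phi=1+\dfrac u\hbar\sum_\zeta\gamma_\zeta(\Jn_\zeta+\kappa\Cut_\zeta)+O(u^2)$.
\item Give $t_a,\hbar,z$ degree $1$. The $(\nu,\mu)$ entry of $\Phi$ is homogeneous of degree $\frac32(\ell(\nu)-\ell(\mu))$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Since $W=R/\omega$, the contribution of $u^jF_j$ to the integrand is $u^j(F_j)_\nu(1+O(u))$ times the leading terms of the $w_\zeta$, where $X=\xi/u$. Its order in $u$ is at least $j-d_\nu(F_j)\geqslant\val F+r$.

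(2) The first identity follows from \eqref{w}, because differentiating $u^{-r}$ times the integrand at fixed $\xi$, instead of at fixed $s$, adds a total derivative.

For the second, fix the number $l_b$ of variables of $G$ in each block. The corresponding part of the integrand is a shuffle product in every block, applied to the function
$$f(s_I,s_{I'})=G^+(s_I)F(s_{I'})\prod_iw_{\zeta(i)}(s_i)\prod R(s_i-s_j)\prod W(s_i-s_j).$$
Here $R$ runs over $i\in I$, $j\in I'$ in different blocks, and $W$ runs over the other pairs in different blocks. Apply \eqref{Jrel} in each block. The translations $T^{-l_b/k_b}$ shift the $\xi_b$ and do not change the integral. So we may reverse the shuffle products and replace $f$ by $\prod_b\zeta_b^{-l_b}f(s_I+\hbar,s_{I'})$. By \eqref{R} and \eqref{w}, the result is the corresponding part of the integrand for $z^kF*TG$.

(3) Put $\ell=\ell(\mu)$. By \eqref{estimate}, a term of $I_\nu(\eps_\mu)$ in which the factors of $\mu$ are cut into $N\geqslant\max(\ell,r)$ pieces contributes to $\Phi$ in order at least $u^{2N-\ell-r}$. The symmetry $(\xi,u)\mapsto(-\xi,-u)$ shows that only powers of $u$ of the parity of $\ell-r$ occur. So $\Phi(0)=1$, and the linear term has two sources.
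\begin{itemize}
\item Two factors $e_k,e_l$ share a block. This contributes $uJ(e_k*e_l)=u(k+l)/\hbar$.
\item One factor $e_{k+l}$ is cut in two. The Gaussian in $\xi_1-\xi_2$ has variance $\varsigma=\hbar\zeta(k+l)/kl$, and integration by parts gives $(\xi_1-\xi_2)^{-2}$ the mean $-1/\varsigma$. By \eqref{cut}, the contribution is $-u\kappa kl/\hbar\zeta$.
\end{itemize}
Hence the linear term in color $\zeta$ is
$$\frac u{2\hbar}\sum_{k,l}\Big((k+l)\,p_{k+l}\partial_{p_k}\partial_{p_l}-\frac\kappa\zeta\,kl\,p_kp_l\partial_{p_{k+l}}\Big).$$
Substituting \eqref{P} gives (3).

(4) The element $\eps_\mu$ has degree $n^2-\frac32\ell$. The kernels $W$ and the functionals $J$ together lower the degree by $n^2-r$, and $u^{-r}$ has degree $r/2$.
\end{proof}

\subsection{Regularity of the connection}
Put $\rho=\Phi^{-1}\hI$, so that $\rho(\eps_\mu)=p_\mu$.

\begin{lemma}\label{reduction}
Let $\zeta$ be the first color and $\zeta^k=1$. Put $\eps=\eps_{k,\zeta}$ and $p=p_{k,\zeta}$, and let $\alpha$ be a formal variable. If $\val F\geqslant0$, then
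$$\rho_\alpha(F):=e^{-\alpha p}\rho(e^{\alpha\eps}*F)=\sum_{j\geqslant0}u^jc_j,\qquad\text{with }c_j\in H[\hbar,\alpha]\text{ and }\deg_\alpha c_j\leqslant j.$$
In particular, $\rho$ takes values in $H\otimes\mathcal O$.
\end{lemma}
\begin{proof}
For $G$ in $l$ variables, put $\mathsf r(G,F_1)=z^{-l}G^+*F_1-F_1*TG$. This is killed by $\rho$. Take $G=g(u\bar y)\eps_{l,\chi}$ for a color $\chi$, and $\val F_1\geqslant0$. Modulo positive valuation we have
\begin{align*}
\mathsf r(G,F_1)&\equiv(\chi^l-1)\,G*F_1&&\text{if }\chi^l\neq1,\\
u^{-1}\mathsf r(G,F_1)&\equiv\big((l\xi/\chi-\hbar\partial_\xi)g\big)(u\bar y)\,\eps_{l,\chi}*F_1&&\text{if }\chi^l=1.
\end{align*}
Since $K[\hbar,\xi]=K[\hbar]\oplus(l\xi/\chi-\hbar\partial_\xi)K[\hbar,\xi]$, we can write
\begin{equation}\label{step}
F=\sum_\mu c_\mu\eps_\mu+\sum u^{-i}\,\mathsf r(G,F_1)+uF_2.
\end{equation}
Here the sums are finite, $c_\mu\in K[\hbar]$, $i\in\{0,1\}$, and $G,F_1,F_2$ have non-negative valuation.

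As $\zeta$ is the first color, $\rho_\alpha(\eps_\mu)=p_\mu$. With $\widetilde G=z^{-l}G^+$ we have
$$e^{\alpha\eps}*\mathsf r(G,F_1)=\mathsf r(G,e^{\alpha\eps}*F_1)+e^{\alpha\eps}*\big(\widetilde G-e^{-\alpha\ad\eps}\widetilde G\big)*F_1.$$
Each $\ad\eps$ raises the valuation by at least $2$. So $\rho_\alpha(u^{-i}\mathsf r(G,F_1))$ is a sum of terms $\alpha^ju^{2j-i}\rho_\alpha(F_3)$ with $j\geqslant1$ and $\val F_3\geqslant0$. Since $2j-i\geqslant j$, iterating \eqref{step} proves the lemma.
\end{proof}

\begin{prop}\label{iso}
The module $\mathcal C_n$ is free of rank $\PL(n)$, and $\rho$ induces an isomorphism $\mathcal C_n\otimes\mathcal O\cong\bigoplus_\bm H_\bm\otimes\mathcal O$.
\end{prop}
\begin{proof}
The map is defined by Proposition \ref{solutions}(2) and Lemma \ref{reduction}. Choose a polynomial $\chi_\zeta$ which agrees to high order with $1$ at $\zeta$ and with $0$ at the other colors. Then $u\,e_k\prod_i\chi_\zeta(s_i/z)$ approximates $\eps_{k,\zeta}$ in $\hY$. Taking products, we see that the image contains an element $p_\mu+O(u)$ for every $\mu$. So the map is onto. Its target is free of rank $\PL(n)$ by \eqref{macmahon}. Hence the $\PL(n)$ generators of Lemma \ref{relations} map to a basis.
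\end{proof}

An operator $O$ on $H$ which preserves content has \emph{finite order in the color $\zeta$} if there is an $N$ with $(\ad P_{m,\zeta})^NO=0$ for all $m$. Such operators form an algebra.

\begin{prop}\label{finite}
We have $\hbar\partial_u\Phi=\Phi A$, where $A$ is a power series in $u$ whose coefficients are polynomial in $\hbar$ on each $H_\bm$. The coefficients of $A$ and $\Phi$ have finite order in the first color.
\end{prop}
\begin{proof}
Put $A^\nabla p_\mu=\rho(\nabla\eps_\mu)\in H\otimes\mathcal O$. By Proposition \ref{solutions}(2),
$$A=\hbar\Phi^{-1}\partial_u\Phi=-2u^{-1}\big(A^\nabla-\theta z+n\hbar/2\big).$$
The middle expression is a power series in $u$, and the right one is polynomial in $\hbar$.

In the notation of Lemma \ref{reduction},
$$e^{-\alpha p}A^\nabla e^{\alpha p}p_\mu=\rho_\alpha\Big(\nabla\eps_\mu+\sum_{i\geqslant1}\frac{\alpha^i}{i!}(-\ad\eps)^{i-1}(\nabla\eps)*\eps_\mu\Big).$$
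Here $\val\nabla\eps_\mu\geqslant-2$, and the coefficient of $\alpha^i$ has valuation at least $2i-4$. So the coefficient of $u^j$ has degree at most $j+3$ in $\alpha$. That is, $(\ad p)^{j+4}$ kills the coefficient of $u^j$ in $A^\nabla$. The operators $\theta$ and $n$ are derivations, so the claim holds for $A$. It follows for $\Phi$ by solving $\hbar\partial_u\Phi=\Phi A$ recursively.
\end{proof}

\subsection{Shift of equivariant parameters}
Let $\tK=K(\sqrt\kappa)$, and let $\Delta$ be the algebra automorphism of $H\otimes\tK[\![\hbar]\!]$ given by
\begin{equation}\label{Delta}
\Delta(P_{m,\zeta})=\Delta_mP_{m,\zeta},\qquad\Delta_m=\sqrt\kappa\,\prod_{a=1}^3\Gamma^*(mt_a/\hbar).
\end{equation}
From now on, functions of $t'$ are expanded as Taylor series in $\hbar$.

\begin{prop}\label{shift}
On each $H_\bm$ there are matrices $U,U'$ over $\tK[\![\hbar,u]\!]$ such that $\det U\neq0$ and
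$$\Delta(t)^{-1}\Phi\,U=\Delta(t')^{-1}\Phi'\,U'.$$
The same holds with the roles of $t_2$ and $t_3$ exchanged.
\end{prop}
\begin{proof}
Let $f$ be a complex polynomial in the variables $uy_i$, symmetric in each color. Write $k_b=o_{\zeta_b}m_b$. By \eqref{Wshift} and Proposition \ref{J}(2),(3),
$$I_\nu(D_1f)=I'_\nu(D_2'f)\prod_b\frac{\binom{m_bt_1/\hbar}{m_b}}{\binom{m_bt_2'/\hbar}{m_b}}.$$
Stirling's formula and $\sum_at_a=0$ give
$$\frac{\binom{mt_1/\hbar}m}{\binom{mt'_2/\hbar}m}=\prod_a\frac{\Gamma(1+mt_a/\hbar)}{\Gamma(1+mt'_a/\hbar)}=C^m\,\frac{\Delta_m(t)}{\Delta_m(t')},\qquad C=\prod_a\frac{t_a^{t_a/\hbar}}{(t'_a)^{t'_a/\hbar}}\in K[\![\hbar]\!]^\times.$$
Therefore
$$\Delta(t)^{-1}\Phi\,\rho(D_1f)=C^{\sum m_\zeta}\,\Delta(t')^{-1}\Phi'\,\rho'(D_2'f),$$
where $\rho'$ is $\rho$ at $t'$. By Lemma \ref{reduction}, both $\rho(D_1f)$ and $\rho'(D_2'f)$ have entries in $K[\![\hbar]\!](\!(u)\!)$. We take such vectors, multiplied by a power of $u$ (and the second by $C^{\sum m_\zeta}$), as the columns of $U$ and $U'$.

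It remains to show that the functionals $f\mapsto I_\nu(D_1f)$ are linearly independent. The leading term of $I_\nu(D_1f)$ in $u$ is a non-zero multiple of the Gaussian mean of $f$ on the locus where $uy_i=\xi_b$ for $i\in B_b$. After rescaling each color by $\sqrt{\hbar\zeta}$, these means are given by positive measures on distinct real diagonal strata. Given a linear relation among them, choose a $\nu$ occurring in it with the largest number of parts. There is a real symmetric polynomial which vanishes on the other strata in the relation, but not on that of $\nu$. Its square violates the relation.

The last claim holds because $e_k$, $J$ and $W$ are symmetric in $t_1,t_2,t_3$.
\end{proof}

\section{Rigidity}\label{sec:rigid}
We regard the $P_{m,\zeta}$ as power sums, so that $H$ has a basis of products of Schur functions $s_\lambda$, where $\lambda=(\lambda^\zeta)$. The word \emph{diagonal} refers to this basis. The operator
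$$\mathsf W=\sum_\zeta\gamma_\zeta(\Jn_\zeta+\Cut_\zeta)$$
is diagonal with eigenvalues $\sum_\zeta\gamma_\zeta c(\lambda^\zeta)$. These eigenvalues are not simple, and the next lemma makes up for that.

\begin{lemma}\label{schur}
An operator $O$ which has finite order in every color and commutes with $\mathsf W$ is diagonal.
\end{lemma}
\begin{proof}
Suppose that $\langle s_\mu,Os_\lambda\rangle\neq0$ and $\mu^\zeta\neq\lambda^\zeta$ for some $\zeta$. We work in this color, and represent a partition $\lambda$ by beads at the positions $\lambda_i-i$. Multiplication by $P=P_{m,\zeta}$ moves one bead from a position $y$ to an empty position $y+m$, in all possible ways and with signs. Such a move raises the content sum by $my+m(m+1)/2$.

Choose $C$ such that, in both $\lambda^\zeta$ and $\mu^\zeta$, all positions below $-C$ are filled and all positions above $C$ are empty. Choose a position $x$ which is filled in $\mu^\zeta$ and empty in $\lambda^\zeta$. Let $(\ad P_{m,\zeta})^NO=0$ for all $m$, and take $m>2NC$. Let $\mu[j]$ be obtained from $\mu$ by moving the bead at $x$ to $x+jm$. For $j\geqslant1$, this is the only bead of $\mu[j]$ which can be moved down by $m$. Hence
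$$0=\big\langle s_{\mu[N]},\big((\ad P)^NO\big)s_\lambda\big\rangle=\sum_{j=0}^N\pm\binom Nj\big\langle s_{\mu[j]},OP^js_\lambda\big\rangle.$$

Suppose that a term with $j\geqslant1$ is non-zero. As $O$ preserves the eigenvalues of $\mathsf W$, some sequence of $j$ moves from $\lambda$ has starting positions with sum $jx+m\binom j2$. If at least two different beads move, this sum is at most $jC+m\binom j2-m$, which is too small. If one bead makes all the moves, it starts at $x$, which is empty. Both cases are impossible. So only the term $j=0$ remains, and $\langle s_\mu,Os_\lambda\rangle=0$, a contradiction.
\end{proof}

On each $H_\bm$, the series $\mathsf G=\Delta^{-1}\Phi\Delta$ has coefficients in $\tK(\!(\hbar)\!)$ and constant term $1$. It has a unique Birkhoff factorization $\mathsf G=\mathsf G_-\mathsf G_+$. Both factors are $1+O(u)$, the factor $\mathsf G_+$ involves only non-negative powers of $\hbar$, and $\mathsf G_--1$ involves only negative ones.

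\begin{theorem}\label{rigid}
We have $\mathsf G_-=e^{E/\hbar}$, where $E=u\sqrt\kappa\,\mathsf W+O(u^2)$ is diagonal and independent of $\hbar$.
\end{theorem}
\begin{proof}
\emph{Step 1: the connection matrix.} By Proposition \ref{finite},
$$B:=\hbar\,\mathsf G_-^{-1}\partial_u\mathsf G_-=\mathsf G_+\Delta^{-1}A\Delta\,\mathsf G_+^{-1}-\hbar(\partial_u\mathsf G_+)\mathsf G_+^{-1}.$$
The first expression has no positive powers of $\hbar$, and the second has no negative ones. So $B=\sum_jB_ju^j$ is independent of $\hbar$. It suffices to prove that $B$ is diagonal.

By Proposition \ref{solutions}(3), $B_0=\sqrt\kappa\,\mathsf W$. By Proposition \ref{solutions}(4), $\mathsf G$ is homogeneous of degree $0$. So $B_{j-1}$ is homogeneous of degree $1+j/2$ in $t$.

Finite order in the first color is preserved by products, by conjugation by $\Delta$, and by taking polar parts in $\hbar$. So each $B_j$ has this property. By Lemma \ref{reduction}, a change in the order of the colors multiplies $\Phi$ on the right by a matrix $1+O(u)$ which is regular in $\hbar$. This does not change $\mathsf G_-$. Hence each $B_j$ has finite order in every color.

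\emph{Step 2: the first off-diagonal term.} Let $j\geqslant2$, and assume that $B_0,\dots,B_{j-2}$ are diagonal. By Lemma \ref{schur}, it suffices to show that $B_{j-1}$ commutes with $B_0$.

Work on one $H_\bm$, substitute $u=\hbar w$, and regard $\mathsf G_-$ as a matrix over $\tK[\![w,\hbar]\!]$. Let $B^0$ be the diagonal part of $B$, and put $\mathsf G^0=\exp\big(\hbar^{-1}\int_0^uB^0du\big)$. Let $\mathsf R$ be the off-diagonal part of $B_{j-1}$. The equation $\partial_w\mathsf G_-=\mathsf G_-B$ gives
$$\mathsf G_-=\big(1+\hbar^{j-1}\mathsf N+O(\hbar^j)\big)\mathsf G^0,\qquad\mathsf N=\int_0^wy^{j-1}e^{yB_0}\,\mathsf R\,e^{-yB_0}\,dy.$$
Let $\partial$ be the derivative in $t$ along $(t'-t)/\hbar$. Put $S=\mathsf G_-(t')^{-1}\mathsf G_-(t)$ and $S^0=\mathsf G^0(t')^{-1}\mathsf G^0(t)$. Taylor expansion at $t'$ gives
\begin{equation}\label{S}
S-S^0=-\hbar^j\,e^{-wB_0}(\partial\mathsf N)e^{wB_0}+O(\hbar^{j+1}).
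\end{equation}

\emph{Step 3: rationality.} The entries of $S^0$ lie in $\tK[\![\hbar,u]\!]$, because $B^0(t)-B^0(t')$ is divisible by $\hbar$. By Proposition \ref{shift},
$$S\cdot\mathsf G_+(t)\Delta(t)^{-1}U=\mathsf G_+(t')\Delta(t')^{-1}U'.$$
So the entries of $S-S^0$ are quotients of elements of $\tK[\![\hbar,u]\!]\subset\tK[w][\![\hbar]\!]$. Consequently the coefficient of $\hbar^j$ in \eqref{S} is a rational function of $w$.

Take an entry $(\lambda,\mu)$ for which $\delta=(B_0)_{\lambda\lambda}-(B_0)_{\mu\mu}$ is non-zero. Then
$$\mathsf N_{\lambda\mu}=\mathsf R_{\lambda\mu}\int_0^wy^{j-1}e^{\delta y}dy=e^{\delta w}\cdot(\text{a polynomial in }w)+(-1)^j(j-1)!\,\frac{\mathsf R_{\lambda\mu}}{\delta^j}.$$
As $e^{-\delta w}$ is not rational, we get $\partial(\mathsf R_{\lambda\mu}/\delta^j)=0$. The same holds with $t_2$ and $t_3$ exchanged, so $\mathsf R_{\lambda\mu}/\delta^j$ is a constant. It is homogeneous of degree $1+j/2-3j/2=1-j\neq0$, and therefore it vanishes. Thus $B_{j-1}$ commutes with $B_0$.
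\end{proof}

\section{Proofs of the main results}

\subsection{The quantum $D$-module}
\begin{proof}[Proof of Theorem \ref{thm:cocenter}]
By Lemma \ref{relations} and Proposition \ref{iso}, it remains to show that $V$ is injective on $\mathcal C_n$.

Define $\mathcal C_n^\Lambda$ in the same way as $\mathcal C_n$, with $\Lambda$ in place of $Y$. By Franzen's theorem \cite{Fr}, the non-equivariant cohomology $H^*(X_n)$ is the quotient of $\C[s]^{S_n}$ by the span of the elements $G^+*F$, taken at $t=0$. These elements are the leading forms in $s$ of the relations of $\mathcal C^\Lambda_n$. So $\mathcal C_n^\Lambda$ is generated by lifts of a basis of $H^*(X_n)$. Their vertex functions are linearly independent, as one sees from the leading term in $z$. Hence $V$ is injective on $\mathcal C^\Lambda_n$.

Now let $F\in\mathcal C_n$ satisfy $V(F)=0$, so that $F$ vanishes in $\mathcal C_n^\Lambda$. By Proposition \ref{J}(4), at $\hbar=-t_3/N$ the definition \eqref{Inu} and the proof of Proposition \ref{solutions}(2) apply to all polynomials in $\Lambda$. So $\hI(F)$ vanishes at infinitely many values of $\hbar$. Its coefficients are Laurent polynomials in $\hbar$, hence $\hI(F)=0$. By Proposition \ref{iso}, $F=0$.
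\end{proof}

\subsection{Comparison with symmetric products}
We use the following description of the Gromov-Witten theory of $\Sym^\bm(\C^3)$.

\begin{theorem}[\cite{JK,Ts}, see also \cite{CCIT}]\label{QRR}
Let $E\in u\End(H_\bm\otimes\tK)[\![u]\!]$ be diagonal. Then there is $\tau\in u(H_\bm\otimes\tK)[\![u]\!]$ such that
$$\Delta\,e^{E/\hbar}\,(H_\bm\otimes\tK)[\![\hbar,u]\!]=L(\tau)\,(H_\bm\otimes\tK)[\![\hbar,u]\!].$$
\end{theorem}

We explain how this form follows from the references, in which the loop variable is $-\hbar$. Put $S_\bm=\prod_\zeta S_{m_\zeta}$. The quantum cohomology of $BS_\bm$ is the center of the group algebra, which acts on $H_\bm$ by the diagonal operators. So the tangent spaces to its Givental cone are the images of $H_\bm[\![\hbar]\!]$ under the operators $e^{E/\hbar}$ \cite{JK}.

The theory of $\Sym^\bm(\C^3)$ is the twist of that of $BS_\bm$ by the inverse Euler class of the representation $(\C^3)^{\sum m_\zeta}$. Tseng's theorem says that its cone is obtained by applying an operator which is a scalar on each sector. A line of weight $t_a$ and age $f$ contributes the factor
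$$t_a^{1/2-f}\exp\sum_{j\geqslant1}\frac{B_{j+1}(f)}{j(j+1)}\Big(\frac\hbar{t_a}\Big)^j,$$
where $B_{j+1}(f)$ is the Bernoulli polynomial. An $m$-cycle has the ages $f=0,\frac1m,\dots,\frac{m-1}m$ for each $a$, and $\sum_fB_{j+1}(f)=m^{-j}B_{j+1}(0)$. So it contributes exactly the factor $\Delta_m$ of \eqref{Delta}. Finally, every tangent space to the twisted cone is the image of $H_\bm[\![\hbar]\!]$ under some $L(\tau)$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{rigid}, $\Phi=\Delta\,e^{E/\hbar}\,\mathsf G_+\Delta^{-1}$. So Theorem \ref{QRR} gives, on each $H_\bm$, a factorization
$$\Phi=L(\tau)\,\Phi_+,\qquad\Phi_+\in1+u\End(H_\bm\otimes\tK)[\![\hbar,u]\!].$$
This is the Birkhoff factorization of $\Phi$. The coefficients of $\Phi$ are Laurent polynomials in $\hbar$ over $K$. By uniqueness, $L(\tau)$ is defined over $K$, and $\Phi_+$ is an invertible matrix over $K[\hbar][\![u]\!]$. The class $\tau$ is the coefficient of $\hbar^{-1}$ in $L(\tau)\mathbf1$. Proposition \ref{solutions}(3) therefore gives $\tau=u\sum_\zeta\gamma_\zeta\mathbf1^\zeta_{(2)}+O(u^2)$.

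Put $\tau_\bm=\theta_\bm z\cdot\mathbf1+\tau$ and $\Psi=u^n\Phi_+\rho$. By Theorem \ref{thm:cocenter} and Proposition \ref{iso}, $\Psi$ is an isomorphism of $\mathcal O$-modules. The string equation gives $L(\tau_\bm)=e^{\theta_\bm z/\hbar}L(\tau)$. So by \eqref{Ihat}, $L(\tau_\bm)\Psi_\bm$ is the $H_\bm$-component of $I$, which is (2). Part (1) now follows from $I\circ\nabla=\hbar z\partial_z\circ I$ and the differential equation for $L$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We have $I=u^ne^{\theta z/\hbar}\Delta\,e^{E/\hbar}\,\mathsf G_+\Delta^{-1}\rho$, where $\mathsf G_+\Delta^{-1}$ is regular and invertible at $\hbar=0$. So modulo $\hbar$, the operator $\nabla$ is conjugate to the diagonal operator
$$\theta z+z\partial_zE=\theta z-\tfrac12u\sqrt\kappa\,\mathsf W+O(u^2).\qedhere$$
\end{proof}

\begin{thebibliography}{COZZ2}
\bibitem[BG]{BG} J.~Bryan and T.~Graber, \emph{The crepant resolution conjecture}, Proc. Sympos. Pure Math. 80, Part 1 (2009).
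\bibitem[BP]{BP} J.~Bryan and R.~Pandharipande, \emph{The local Gromov-Witten theory of curves}, J. Amer. Math. Soc. 21 (2008).
\bibitem[COZZ1]{COZZ1} Y.~Cao, A.~Okounkov, Y.~Zhou and Z.~Zhou, \emph{Stable envelopes for critical loci}, arXiv:2512.23929.
\bibitem[COZZ2]{COZZ2} Y.~Cao, A.~Okounkov, Y.~Zhou and Z.~Zhou, \emph{Shifted quantum groups via critical stable envelopes}, arXiv:2601.01518.
\bibitem[CZ]{CZ} Y.~Cao and G.~Zhao, \emph{Quasimaps to quivers with potentials}, arXiv:2306.01302.
\bibitem[CCIT]{CCIT} T.~Coates, A.~Corti, H.~Iritani and H.-H.~Tseng, \emph{Computing genus-zero twisted Gromov-Witten invariants}, Duke Math. J. 147 (2009).
\bibitem[Dav]{Dav} B.~Davison, \emph{Affine BPS algebras, W algebras, and the cohomological Hall algebra of $\mathbb A^2$}, arXiv:2209.05971.
\bibitem[DVV]{DVV} R.~Dijkgraaf, E.~Verlinde and H.~Verlinde, \emph{Matrix string theory}, Nuclear Phys. B 500 (1997).
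\bibitem[FHHSY]{FHHSY} B.~Feigin, K.~Hashizume, A.~Hoshino, J.~Shiraishi and S.~Yanagida, \emph{A commutative algebra on degenerate $\mathbb{CP}^1$ and Macdonald polynomials}, J. Math. Phys. 50 (2009).
\bibitem[FJMM]{FJMM} B.~Feigin, M.~Jimbo, T.~Miwa and E.~Mukhin, \emph{Quantum toroidal $\mathfrak{gl}_1$ and Bethe ansatz}, arXiv:1502.07194.
\bibitem[Fr]{Fr} H.~Franzen, \emph{On cohomology rings of non-commutative Hilbert schemes and CoHa-modules}, Math. Res. Lett. 23 (2016).
\bibitem[Ir1]{Ir1} H.~Iritani, \emph{Quantum cohomology of blowups}, arXiv:2307.13555.
\bibitem[Ir2]{Ir2} H.~Iritani, \emph{Shift operators and toric mirror theorem}, Geom. Topol. 21 (2017).
\bibitem[JK]{JK} T.~Jarvis and T.~Kimura, \emph{Orbifold quantum cohomology of the classifying space of a finite group}, Contemp. Math. 310 (2002).
\bibitem[KT]{KT} I.~Karpov and F.~Thimm, \emph{Universal curve counting in Calabi-Yau 4-folds}, arXiv:2611.02717.
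\bibitem[Ko]{Ko} M.~Kolo\u glu, \emph{Quantum vacua of 2d maximally supersymmetric Yang-Mills theory}, arXiv:1609.08232.
\bibitem[N]{N} A.~Negu\c t, \emph{The shuffle algebra revisited}, Int. Math. Res. Not. (2014).
\bibitem[NS]{NS} N.~Nekrasov and S.~Shatashvili, \emph{Quantization of integrable systems and four dimensional gauge theories}, XVIth International Congress on Mathematical Physics (2010).
\bibitem[OP]{OP} A.~Okounkov and R.~Pandharipande, \emph{Quantum cohomology of the Hilbert scheme of points in the plane}, Invent. Math. 179 (2010).
\bibitem[PT]{PT} T.~P\u adurariu and Y.~Toda, \emph{Categorical and K-theoretic Donaldson-Thomas theory of $\C^3$ (part I)}, arXiv:2207.01899.
\bibitem[PTs]{PTs} R.~Pandharipande and H.-H.~Tseng, \emph{Higher genus Gromov-Witten theory of $\Hilb^n(\C^2)$ and CohFTs associated to local curves}, Forum Math. Pi 7 (2019).
\bibitem[RSYZ]{RSYZ} M.~Rap\v c\'ak, Y.~Soibelman, Y.~Yang and G.~Zhao, \emph{Cohomological Hall algebras and perverse coherent sheaves on toric Calabi-Yau 3-folds}, arXiv:2007.13365.
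\bibitem[SV]{SV} O.~Schiffmann and E.~Vasserot, \emph{Cherednik algebras, W-algebras and the equivariant cohomology of the moduli space of instantons on $\mathbb A^2$}, Publ. Math. IH\'ES 118 (2013).
\bibitem[Ts]{Ts} H.-H.~Tseng, \emph{Orbifold quantum Riemann-Roch, Lefschetz and Serre}, Geom. Topol. 14 (2010).
\bibitem[W]{W} R.~Webb, \emph{The abelian-nonabelian correspondence for $I$-functions}, Int. Math. Res. Not. (2023).
\end{thebibliography}
\end{document}
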